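\documentclass[11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{thmtools,thm-restate}
\usepackage{enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\DeclareMathOperator{\stab}{stab}
\DeclareMathOperator{\rank}{rank}

\title{The Schrijver--Seymour conjecture for representable matroids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Given a matroid whose elements carry weights from an abelian group, how many different weights do its bases have? In 1990, Schrijver and Seymour conjectured a lower bound that extends Kneser's addition theorem to matroids. We prove their conjecture for every abelian group and every matroid that is representable over some field. In particular, this settles the problem for spanning trees of graphs. The conjecture remains open for non-representable matroids.

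The induction in our proof resembles the construction of the standard colorings of B\'erczi and Schwarcz, which reduce a matroid to a partition matroid of the same rank. We encode the weights in a field extension and contract vectors of the resulting vector space in general position. This leads to a Kneser-type theorem for determinants that holds in every characteristic. As a consequence, we show that a representable matroid either has many basis weights, or it contains both a monochromatic circuit and a monochromatic cut.
\end{abstract}

\section{Introduction} \label{sec:intro}

Many addition theorems estimate the number of values that a sum can take when its terms are chosen under a combinatorial constraint. The terms may come from prescribed sets, they may be a fixed number of members of a sequence, or they may be the weights of the edges of a spanning tree. In each of these cases the feasible choices are the bases of a matroid, and one may hope for a single inequality that covers all of them.

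Let $M$ be a matroid on a finite ground set $S$, let $\Gamma$ be an abelian group, and let $w\colon S\to\Gamma$ be a weight function. We denote the \textbf{set of basis weights} by
\[
w(M):=\Big\{\sum_{e\in B}w(e):\ B\ \text{is a basis of $M$}\Big\}.
\]
The \textbf{stabilizer} of a set $A\subseteq\Gamma$ is the subgroup $\stab(A):=\{g\in\Gamma:\ A+g=A\}$. The following was proposed in \cite{SS90}.

\begin{conj}[Schrijver and Seymour] \label{conj:ss}
Let $M$ be a matroid of rank $r$, let $w\colon S\to\Gamma$, and let $H=\stab(w(M))$. Then
\begin{equation} \label{eq:ss}
|w(M)|\ \geq\ |H|\cdot\Big(\sum_{Q\in\Gamma/H}r_M\big(w^{-1}(Q)\big)-r+1\Big).
\end{equation}
\end{conj}

When $M$ is the direct sum of two matroids of rank one, $w(M)$ is a sumset $A+B$ and \eqref{eq:ss} reads $|A+B|\geq|A+H|+|B+H|-|H|$. This is Kneser's theorem \cite{Kne53}.

\paragraph{\it Previous work}

Schrijver and Seymour \cite{SS90}, whose starting point was the number of different weights of spanning trees, verified the conjecture for groups of prime order. DeVos, Goddyn and Mohar \cite{DGM09} proved it for all groups when $M$ arises from a uniform matroid by adding parallel elements. This case already implies several theorems on subsequence sums. The conjecture is also known for cyclic groups of prime power order and for groups whose order is the product of two primes, see \cite{DGM09,LX24}.

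The problem received new attention through optimization over group-labeled bases \cite{LX24,HIMOS24}, as \eqref{eq:ss} implies that a basis of prescribed weight, if it exists, can be found close to any given basis. Recently, Liu, Oki and Xu \cite{LOX26} obtained such a proximity theorem without relying on the conjecture. To our knowledge, \eqref{eq:ss} has been open for general groups even in the graphic case.

In a different direction, Hou, Leung and Xiang \cite{HLX02} proved an analogue of Kneser's theorem for products of subspaces in a separable field extension, and showed that it implies the original theorem. The separability assumption was removed by Bachoc, Serra and Z\'emor \cite{BSZ18}.

B\'erczi and Schwarcz \cite{BS20} studied rank-preserving reductions of matroids to partition matroids. They called such a reduction a standard coloring if it is obtained by contracting one parallel class after the other, or equivalently, by deleting one cut after the other. Their main result implies that binary matroids have no other rank-preserving reductions to partition matroids.

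\paragraph{\it Our results}

Our main result is the following.

\begin{restatable}{thm}{thmmain} \label{thm:main}
Conjecture~\ref{conj:ss} holds for every abelian group and every matroid that is representable over some field.
\end{restatable}

No relation is assumed between the field and the group. The theorem covers graphic, cographic, regular, binary and transversal matroids, as well as gammoids and the matroids of \cite{DGM09}. We emphasize that we do not prove the conjecture for non-representable matroids, since determinants are essential in our argument.

A standard coloring exhibits a sumset inside $w(M)$, but we will see that all of these sumsets can be too small. Our approach is to replace the weighted matroid by a vector space over a subfield of a larger field. This space has many more vectors to contract, and those in general position give the right bound. The statement that we obtain is of independent interest. For a field extension $L$ of $k$ and a $k$-subspace $A\subseteq L$, let $\stab(A):=\{u\in L:\ uA\subseteq A\}$.

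\begin{restatable}{thm}{thmdet} \label{thm:det}
Let $L$ be a finite extension of an infinite field $k$, let $r\geq 1$, and let $F$ be a $k$-subspace of $L^r$ that spans $L^r$ over $L$. Let $D$ be the $k$-subspace of $L$ spanned by the determinants $\det(y_1,\dots,y_r)$ with $y_1,\dots,y_r\in F$. If $\stab(D)=k$, then
\[
\dim_k D\ \geq\ \dim_k F-r+1.
\]
\end{restatable}

For $r=2$ and $F=A\oplus B$, this is the linear Kneser theorem of \cite{HLX02,BSZ18} for finite extensions. Our proof uses a result of \cite{BSZ18}, but only when the extension is inseparable. In particular, it is self-contained for matroids representable in characteristic zero.

Theorem~\ref{thm:main} yields the following pair of alternatives. Here a subset of $S$ is called \textbf{monochromatic} if the weights of its elements lie in a single coset of $\stab(w(M))$.

\begin{restatable}{cor}{cormono} \label{cor:mono}
Let $M$ be a representable matroid of rank $r$ on $n$ elements, let $w\colon S\to\Gamma$, and let $H=\stab(w(M))$.
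\begin{enumerate}
\item Either $M$ has a monochromatic circuit, or $|w(M)|\geq(n-r+1)\cdot|H|$.
\item Either $M$ has a monochromatic cut, or $|w(M)|\geq(r+1)\cdot|H|$.
\end{enumerate}
\end{restatable}

Finally, we state the answer for spanning trees.

\begin{restatable}{cor}{cortree} \label{cor:tree}
Let $G$ be a connected graph on $n$ vertices with edge weights from an abelian group $\Gamma$. Let $A$ be the set of weights of its spanning trees and let $H=\stab(A)$. For $Q\in\Gamma/H$, let $c(Q)$ be the number of components of the spanning subgraph formed by the edges with weight in $Q$. Then
\[
|A|\ \geq\ |H|\cdot\Big(\sum_{Q\in\Gamma/H}\big(n-c(Q)\big)-n+2\Big).
\]
Furthermore, if $|\Gamma|\leq n$ and no cut of $G$ has all its weights in a coset of a proper subgroup of $\Gamma$, then $A=\Gamma$.
\end{restatable}

\section{Preliminaries} \label{sec:prelim}

\paragraph{\it Matroids}

We refer to \cite{Oxl11} for basic notions. The rank function of $M$ is denoted by $r_M$. A \textbf{cut} is the complement of a hyperplane, that is, a circuit of the dual matroid $M^*$. A matroid of rank $r$ is \textbf{representable} over a field $K$ if there are vectors $v_e\in K^r$ for $e\in S$ such that a set is independent exactly when its vectors are linearly independent. The same vectors represent the matroid over every extension of $K$, and the dual matroid is representable over $K$ as well.

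\paragraph{\it Standard colorings}

Following \cite{BS20}, a partition $S=S_1\cup\dots\cup S_r$ of the ground set of a loopless matroid of rank $r$ into non-empty color classes is a \textbf{standard coloring} if $S_1\cup\dots\cup S_i$ is a flat for every $i$. The first class $S_1$ is then a parallel class, the last class $S_r$ is a cut, and $S_2,\dots,S_r$ is a standard coloring of $M/S_1$. Picking one element from each class always results in a basis, called a \textbf{rainbow} basis.

\paragraph{\it Field extensions}

Throughout, $k$ is an infinite field and $L$ is a finite extension of $k$. Subspaces, linear maps and dimensions are meant over $k$ unless stated otherwise. For subspaces $A,B\subseteq L$, we denote by $AB$ the subspace spanned by the products $ab$ with $a\in A$ and $b\in B$. The set $\stab(A)$ is a subring of $L$ containing $k$, hence it is a field, and $A$ is a vector space over it.

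Fix a non-zero linear map $\tau\colon L\to k$. The bilinear form $(a,b)\mapsto\tau(ab)$ is non-degenerate, and we write $A^\perp$ for the orthogonal complement of $A$. Note that $\dim A^\perp=\dim L-\dim A$ and $\stab(A^\perp)=\stab(A)$. We will use the following theorem from \cite{BSZ18}. Its crucial feature is that the field $k'$ does not depend on $B$.

\begin{thm}[Bachoc, Serra and Z\'emor] \label{thm:bsz}
Let $N$ be a non-zero subspace of $L$. Either $\dim NB\geq\dim N+\dim B-1$ holds for every non-zero subspace $B\subseteq L$, or there is a field $k\subsetneq k'\subseteq L$ such that $k'\subseteq\stab(NB)$ for every non-zero subspace $B\subseteq L$ violating this inequality.
\end{thm}

It implies a linear version of the lemma on unions that appears in proofs of Kneser's theorem, see e.g.\ \cite{Ruz09}.

\begin{lem} \label{lem:union}
Let $D\subseteq L$ be a non-zero subspace with $\stab(D)=k$. If $D$ is a sum of non-zero subspaces $T$, each satisfying $\dim T+\dim\stab(T)\geq m$, then $\dim D\geq m-1$.
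\end{lem}
\begin{proof}
If $D=L$, then $L=k$ and $m\leq 2$, so the statement holds. Hence we may assume that $N:=D^\perp$ is non-zero. Suppose that $\dim D\leq m-2$. Let $T$ be any of the summands and let $H=\stab(T)$. Then $N\subseteq NH\subseteq T^\perp$ and
\[
\dim T^\perp-\dim N=\dim D-\dim T\leq\dim H-2.
\]
Both $NH$ and $T^\perp$ are vector spaces over $H$, so the difference of their dimensions is divisible by $\dim H$. Therefore $NH=T^\perp$ and $\dim NH<\dim N+\dim H-1$. By Theorem~\ref{thm:bsz}, there is a field $k'\neq k$, depending only on $N$, that is contained in $\stab(T^\perp)=\stab(T)$. As this holds for every summand, we get $k'\subseteq\stab(D)$, a contradiction.
\end{proof}

\paragraph{\it General position}

A subset of a finite-dimensional vector space over $k$ is \textbf{open} if its complement is the common zero set of some polynomials. As $k$ is infinite, a polynomial that vanishes on a non-empty open set is identically zero. In particular, two non-empty open sets intersect. Furthermore, if a multilinear map sends a non-empty open set into a subspace, then all of its values lie in that subspace. If the entries of a matrix depend polynomially on a point, then the points where its rank is maximum form a non-empty open set.

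The first step of the recursion in the next lemma is a classical observation of Flanders \cite{Fla62}. We will need the second step as well.

\begin{lem} \label{lem:rank}
Let $\mu$ and $\nu$ be linear maps between the same two finite-dimensional spaces such that $\rank(\mu+t\nu)\leq\rank\mu$ for every $t\in k$. Then for every $u_0\in\ker\mu$ there exist $u_1,u_2,\dots$ with $\mu(u_{i+1})+\nu(u_i)=0$ for all $i\geq 0$.
\end{lem}
\begin{proof}
Let $\rho=\rank\mu$, and choose bases in which
\[
\mu=\begin{pmatrix}I_\rho&0\\0&0\end{pmatrix},\qquad
\nu=\begin{pmatrix}A&B\\ *&*\end{pmatrix},\qquad
u_0=\begin{pmatrix}0\\v\end{pmatrix}.
\]
Regard $t$ as an indeterminate. The minors of $\mu+t\nu$ of size $\rho+1$ vanish at every element of $k$, so they are zero polynomials. The matrix $I_\rho+tA$ is invertible over the power series ring $k[[t]]$. Hence the first $\rho$ rows of $\mu+t\nu$ span its row space over the fraction field of $k[[t]]$. These rows annihilate
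\[
u(t):=\begin{pmatrix}-t(I_\rho+tA)^{-1}Bv\\v\end{pmatrix}=u_0+u_1t+u_2t^2+\dots,
\]
so $(\mu+t\nu)u(t)=0$. The lemma follows by comparing coefficients.
\end{proof}

\section{Standard colorings in general position} \label{sec:general}

\subsection{From matroids to subspaces} \label{sec:subspaces}

The weights of the rainbow bases of a standard coloring form the sumset $w(S_1)+\dots+w(S_r)$, where $w(S_i)$ is the set of weights occurring in $S_i$. Thus every standard coloring gives a lower bound on $|w(M)|$. For groups of prime order, contracting one parallel class at a time and applying the Cauchy--Davenport theorem is in essence the approach of \cite{SS90}.

For other groups, it may happen that no reduction of $M$ to a partition matroid suffices. Let $r\geq 3$ and $\Gamma=GF(2)^r$, let $M$ be the binary matroid of the non-zero vectors of $\Gamma$, and let $w$ be the identity. Then $w(M)=\Gamma-\{0\}$, the stabilizer is trivial, and the right-hand side of \eqref{eq:ss} is $2^r-r$. By \cite{BS20}, every rank-preserving reduction of $M$ to a partition matroid is a standard coloring. A rainbow basis has exactly one element outside the hyperplane $S_1\cup\dots\cup S_{r-1}$, so its weight is also outside this hyperplane. Hence the reduction accounts for at most $2^{r-1}<2^r-r$ weights.

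We work with a larger object. In the rest of this section, $V=L^r$ and $F$ is a subspace of $V$ that spans $V$ over $L$. We denote the span of the determinants of $r$-tuples from $F$ by $D(F)$, or simply by $D$. We call $F$ \textbf{saturated} if no larger subspace $F'\subseteq V$ satisfies $D(F')=D(F)$. Enlarging a set until it becomes maximal with a given sum or product is a common step in addition theory, see e.g.\ \cite{BSZ18}.

Linear independence over $L$ turns $F-\{0\}$ into an infinite matroid of rank $r$. If $x_1,\dots,x_{r-1}\in F$ are independent over $L$, then the flats
\[
F\cap Lx_1\ \subset\ F\cap(Lx_1+Lx_2)\ \subset\ \dots\ \subset\ F\cap(Lx_1+\dots+Lx_{r-1})\ \subset\ F
\]
define a standard coloring. We will choose these vectors in general position, in the spirit of the general hyperplane sections of Lov\'asz \cite{Lov77}. If the first color class is as small as possible, then we contract it and use induction. Otherwise, we will show that the last color class yields a subspace of $D$ to which Lemma~\ref{lem:union} applies.

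\subsection{The first color class} \label{sec:first}

For a non-zero $x\in F$, define
\[
U_x:=\{u\in L:\ ux\in F\},
\]
and let $D_x\subseteq D$ be the span of the values $\det(x,y_2,\dots,y_r)$ with $y_2,\dots,y_r\in F$. Thus $U_xx=F\cap Lx$ is the parallel class of $x$ together with zero, while $D_x$ is the span of determinants after contracting this class. We call $x$ \textbf{general} if $\dim U_x$ is minimum among the non-zero vectors of $F$.

For $y\in F$, let $\mu_y\colon L\to V/F$ be the linear map $u\mapsto uy+F$. It depends linearly on $y$, and $\ker\mu_x=U_x$. Hence a non-zero vector $x$ is general if and only if $\mu_x$ has maximum rank among the maps $\mu_y$. In particular, the general vectors form a non-empty open subset of $F$.

\begin{lem} \label{lem:first}
Assume that $r\geq 2$ and $F$ is saturated, and let $x\in F$ be general.
\begin{enumerate}[(i)]
\item We have $uy\in F+Lx$ for all $u\in U_x$ and $y\in F$. \label{it:i}
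\item We have $U_x=\stab(D_x)$. In particular, $U_x$ is a field. \label{it:ii}
\item For every $u\in U_x$, there is a linear map $c\colon F\to L$ such that all $y,z\in F$ satisfy \label{it:iii}
\[
uy+c(y)x\in F\qquad\text{and}\qquad c(y)z+c(z)y\in F+Lx.
\]
\end{enumerate}
\end{lem}
\begin{proof}
Let $u\in U_x$ and $y\in F$. As $\mu_x+t\mu_y=\mu_{x+ty}$, Lemma~\ref{lem:rank} applies to $\mu_x$ and $\mu_y$. It gives $u_1,u_2\in L$ with
\begin{equation} \label{eq:two}
uy+u_1x\in F\qquad\text{and}\qquad u_1y+u_2x\in F.
\end{equation}
The first relation proves (\ref{it:i}). It also shows that
\[
u\cdot\det(x,y,y_3,\dots,y_r)=\det(x,uy+u_1x,y_3,\dots,y_r)\in D_x
\]
for all $y_3,\dots,y_r\in F$, hence $U_x\subseteq\stab(D_x)$.

Conversely, let $v\in\stab(D_x)$ and $F'=F+k\cdot vx$. The space $D(F')$ is spanned by determinants whose arguments either lie in $F$ or are equal to $vx$. Such a determinant is zero if $vx$ appears at least twice, and it lies in $vD_x\subseteq D$ if $vx$ appears once. Hence $D(F')=D$. As $F$ is saturated, we get $vx\in F$. This proves (\ref{it:ii}).

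By (\ref{it:i}), we can choose $c(y)$ with $uy+c(y)x\in F$ for each member $y$ of a basis of $F$. Extending $c$ linearly, this relation holds for every $y\in F$. Comparing it with \eqref{eq:two} gives $c(y)-u_1\in U_x$. Therefore, by (\ref{it:i}) and the second relation of \eqref{eq:two},
\[
c(y)y=\big(c(y)-u_1\big)y+u_1y\in F+Lx\qquad\text{for every $y\in F$.}
\]
Since $c(y)z+c(z)y=c(y+z)(y+z)-c(y)y-c(z)z$, this proves (\ref{it:iii}).
\end{proof}

\subsection{The last color class} \label{sec:last}

Assume that $r\geq 2$. For $X=(x_1,\dots,x_{r-1})\in F^{r-1}$, consider the linear map
\[
\varphi_X\colon F\to L,\qquad \varphi_X(y):=\det(x_1,\dots,x_{r-1},y).
\]
Let $T_X\subseteq D$ be its image, let $P_X$ be its kernel, and let $H_X:=\stab(T_X)$. We call $X$ \textbf{general} if $x_1$ is general and $\dim T_X$ is maximum over all of $F^{r-1}$. The general tuples form a non-empty open set.

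For a general $X$, we have $T_X\neq 0$ because $F$ spans $V$. Thus $x_1,\dots,x_{r-1}$ are independent over $L$ and
\[
P_X=F\cap(Lx_1+\dots+Lx_{r-1}).
\]
In other words, $F-P_X$ is the last class of the standard coloring defined by $X$.

\begin{lem} \label{lem:coeff}
Let $X$ be general. If $z=b_1x_1+\dots+b_{r-1}x_{r-1}\in P_X$ with $b_i\in L$, then $b_i\in H_X$ for every $i$.
\end{lem}
\begin{proof}
Let $y\in F$, and let $X'$ be obtained from $X$ by replacing $x_i$ with $y$. The map $\varphi_X+t\varphi_{X'}$ belongs to the tuple in which $x_i$ is replaced with $x_i+ty$, so its rank is at most that of $\varphi_X$. As $z\in\ker\varphi_X$, Lemma~\ref{lem:rank} gives $\varphi_{X'}(z)\in T_X$. On the other hand, $\varphi_{X'}(z)=b_i\cdot\varphi_{X'}(x_i)=-b_i\cdot\varphi_X(y)$. Since $y$ was arbitrary, $b_iT_X\subseteq T_X$ follows.
\end{proof}

The next lemma shows that if the first color class is large, then the first $r-1$ classes together fit into the stabilizer of the last one.

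\begin{lem} \label{lem:last}
Assume that $r\geq 2$, that $F$ is saturated, that $\stab(D)=k$, and that $U_x\neq k$ for general $x$. Then $D$ is the sum of the spaces $T_X$, taken over the general tuples $X$ with $\dim P_X\leq\dim H_X$.
\end{lem}
\begin{proof}
Let $x$ be the first entry of some general tuple. The set of such vectors contains a non-empty open subset of $F$, so the corresponding spaces $D_x$ sum up to $D$. Hence it suffices to show that $D_x$ is contained in the sum in question.

Choose $u\in U_x-k$, and let $c$ be the map given by Lemma~\ref{lem:first}(\ref{it:iii}). As $u\notin\stab(D)$, there is a vector $y_0\in F$ with $uy_0\notin F$. Set $a:=c(y_0)$. Since $uy_0+ax\in F$, we have $ax\notin F$. By Lemma~\ref{lem:first}(\ref{it:ii}), this means that
\begin{equation} \label{eq:a}
a\notin\stab(D_x).
\end{equation}

Let $\Omega$ be the set of general tuples with first entry $x$, viewed as a non-empty open subset of $F^{r-2}$. For $r=2$, it consists of a single point. Define
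\[
\Omega':=\{X\in\Omega:\ a\notin H_X\}=\{X\in\Omega:\ \dim(T_X+aT_X)>\dim T_X\}.
\]
As $\dim T_X$ is constant on $\Omega$, the set $\Omega'$ is open. The spaces $T_X$ with $X\in\Omega$ sum up to $D_x$, so $\Omega'$ is non-empty by \eqref{eq:a}. Consequently, the spaces $T_X$ with $X\in\Omega'$ also sum up to $D_x$. It remains to verify that $\dim P_X\leq\dim H_X$ for every $X=(x,x_2,\dots,x_{r-1})\in\Omega'$.

As $U_xx\subseteq P_X$, Lemma~\ref{lem:coeff} gives $U_x\subseteq H_X$, and in particular $u\in H_X$. Let
\[
z=b_1x+b_2x_2+\dots+b_{r-1}x_{r-1}\in P_X.
\]
The vector $uz+c(z)x$ lies in $F$, and hence in $P_X$. By Lemma~\ref{lem:coeff}, both $b_1$ and $ub_1+c(z)$ are in $H_X$, so $c(z)\in H_X$. Thus $z\mapsto c(z)+U_x$ is a linear map from $P_X$ to $H_X/U_x$.

We claim that its kernel is contained in $U_xx$. Assume that $c(z)\in U_x$. Then $c(z)y_0\in F+Lx$ by Lemma~\ref{lem:first}(\ref{it:i}). As $az+c(z)y_0\in F+Lx$ by Lemma~\ref{lem:first}(\ref{it:iii}), there exists $b\in L$ with $az+bx\in F$. This vector lies in $P_X$, so Lemma~\ref{lem:coeff} gives $ab_i\in H_X$ for $i\geq 2$. But $H_X$ is a field that contains $b_i$ and does not contain $a$. Therefore $b_i=0$ for all $i\geq 2$, that is, $z\in F\cap Lx=U_xx$. We conclude that
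\[
\dim P_X\leq\dim U_x+\dim(H_X/U_x)=\dim H_X.\qedhere
\]
\end{proof}

\subsection{A Kneser-type theorem for determinants} \label{sec:det}

We can now combine the two cases.

\thmdet*
\begin{proof}
We use induction on $r$. If $r=1$, then $D=F$ and there is nothing to prove. Let $r\geq 2$. Enlarging $F$ without changing $D$ only makes the statement stronger, so we may assume that $F$ is saturated.

Assume first that $U_x=k$ for a general $x\in F$. Let $\overline F$ be the image of $F$ in $V/Lx$. As $F\cap Lx=kx$, we have $\dim\overline F=\dim F-1$. Identify $V/Lx$ with $L^{r-1}$ in such a way that $\det(x,\cdot,\dots,\cdot)$ becomes the determinant. Then $\overline F$ spans $L^{r-1}$ over $L$ and $D(\overline F)=D_x$. By Lemma~\ref{lem:first}(\ref{it:ii}), $\stab(D_x)=U_x=k$. Hence the induction hypothesis applies, and
\[
\dim D\geq\dim D_x\geq(\dim F-1)-(r-1)+1=\dim F-r+1.
\]

Assume now that $U_x\neq k$ for general $x$. By Lemma~\ref{lem:last}, $D$ is a sum of non-zero spaces $T_X$ that satisfy
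\[
\dim T_X+\dim\stab(T_X)\geq\dim T_X+\dim P_X=\dim F.
\]
Lemma~\ref{lem:union} then gives $\dim D\geq\dim F-1\geq\dim F-r+1$.
\end{proof}

Let us observe that the second case cannot occur if $L$ is separable over $k$. Indeed, there are then only finitely many fields $k\subsetneq k'\subseteq L$. In the second case, every general vector lies in one of the corresponding subspaces $\{x\in F:\ k'x\subseteq F\}$ by Lemma~\ref{lem:first}(\ref{it:ii}). Finitely many proper subspaces cannot cover a non-empty open set, so $k'F\subseteq F$ for one of these fields. This contradicts $\stab(D)=k$. Thus neither Theorem~\ref{thm:bsz} nor Section~\ref{sec:last} is needed in the separable case.

\section{Consequences} \label{sec:consequences}

\subsection{Weights of bases}

We pass from groups to fields by representing group elements as monomials. The idea of deducing addition theorems from their linear analogues in such a way is due to Hou, Leung and Xiang \cite{HLX02}.

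\thmmain*
\begin{proof}
Let $M$ be represented by vectors $v_e\in K^r$ over a field $K$. The case $r=0$ is trivial, so assume that $r\geq 1$. The set $w(M)$ is finite and non-empty, and it is a union of cosets of $H$. Its image in $\Gamma/H$ has $|w(M)|/|H|$ elements and trivial stabilizer. Hence, after replacing $\Gamma$ with $\Gamma/H$, we may assume that $A:=w(M)$ has trivial stabilizer. We have to prove that
\begin{equation} \label{eq:goal}
|A|\geq\sum_{g\in\Gamma}r_M\big(w^{-1}(g)\big)-r+1.
\end{equation}

Next we reduce to finite groups. We may assume that $\Gamma$ is generated by the weights of the elements. Then $\Gamma$ has a finite quotient such that the quotient map is injective on the finite set
\[
Z:=\{w(e):\ e\in S\}\cup\{a_1+a_2-a_3:\ a_1,a_2,a_3\in A\}.
\]
As $A\subseteq Z$, passing to this quotient changes neither side of \eqref{eq:goal}. The image of $A$ still has trivial stabilizer. Indeed, any element stabilizing it is the image of a difference $g$ of two elements of $A$. Then $A$ and $A+g$ are subsets of $Z$ with the same image, so $A+g=A$ and $g=0$.

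If $\Gamma$ is trivial, then both sides of \eqref{eq:goal} are equal to one. Otherwise, write $\Gamma=\mathbb{Z}_{n_1}\times\dots\times\mathbb{Z}_{n_d}$ with $d\geq 1$. Take indeterminates $s_1,\dots,s_d$, and set
\[
L:=K(s_1,\dots,s_d),\qquad k:=K(s_1^{n_1},\dots,s_d^{n_d}).
\]
The field $k$ is infinite. For $g=(g_1,\dots,g_d)\in\Gamma$ with $0\leq g_i<n_i$, let $m_g:=s_1^{g_1}\cdots s_d^{g_d}$. These monomials form a basis of $L$ over $k$, and $m_gm_h$ is a non-zero scalar multiple of $m_{g+h}$.

Let $F\subseteq L^r$ be the $k$-span of the vectors $m_{w(e)}v_e$ for $e\in S$. It spans $L^r$ over $L$. Since $L^r$ is the direct sum of the subspaces $m_gk^r$, we get
\[
\dim F=\sum_{g\in\Gamma}r_M\big(w^{-1}(g)\big).
\]
The space $D=D(F)$ is spanned by the determinants
\[
\det\big(m_{w(e_1)}v_{e_1},\dots,m_{w(e_r)}v_{e_r}\big)=m_{w(e_1)}\cdots m_{w(e_r)}\cdot\det(v_{e_1},\dots,v_{e_r}).
\]
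Such a determinant is a non-zero scalar multiple of $m_{w(e_1)+\dots+w(e_r)}$ if $e_1,\dots,e_r$ form a basis of $M$, and it is zero otherwise. Hence $\{m_g:\ g\in A\}$ is a basis of $D$, and $\dim D=|A|$.

Finally, let $u=\sum_{g}\lambda_gm_g\in\stab(D)$, where $\lambda_g\in k$. For $h\in A$, the coefficient of $m_{g+h}$ in $um_h\in D$ is non-zero whenever $\lambda_g\neq 0$. Thus $\lambda_g\neq 0$ implies $A+g\subseteq A$, and so $g=0$. This shows that $\stab(D)=k$, and \eqref{eq:goal} follows from Theorem~\ref{thm:det}.
\end{proof}

The bound is attained by connected binary matroids of every rank $r\geq 2$. To see this, take the matroid of the non-zero vectors of $\Gamma=GF(2)^r$ with the identity as weight function, and add parallel copies of $r-1$ independent vectors, each with weight zero. Every basis contains a non-empty independent set of original elements, so its weight is non-zero. Hence $w(M)=\Gamma-\{0\}$, while the right-hand side of \eqref{eq:ss} is $(2^r-1)+(r-1)-r+1=2^r-1$.

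\subsection{Monochromatic circuits and cuts}

\cormono*
\begin{proof}
If there is no monochromatic circuit, then $w^{-1}(Q)$ is independent for every $Q\in\Gamma/H$. The sum in \eqref{eq:ss} is then equal to $n$, so the first statement follows from Theorem~\ref{thm:main}.

The bases of $M^*$ are the complements of the bases of $M$. Hence $w(M^*)$ is a translate of $-w(M)$, and it has the same size and the same stabilizer as $w(M)$. As $M^*$ is representable and has rank $n-r$, the second statement is obtained by applying the first one to $M^*$.
\end{proof}

\subsection{Graphic matroids}

Graphic matroids are representable over the rationals. For them, the extension used in the proof of Theorem~\ref{thm:main} can be chosen to be separable, so the argument does not depend on Theorem~\ref{thm:bsz}.

\cortree*
\begin{proof}
The graphic matroid of $G$ has rank $n-1$, its bases are the spanning trees, and the set of edges with weight in $Q$ has rank $n-c(Q)$. Thus the inequality is a special case of Theorem~\ref{thm:main}.

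For the second part, suppose that $A\neq\Gamma$. Then $H$ is a proper subgroup of $\Gamma$, so there is no monochromatic cut by assumption. Corollary~\ref{cor:mono} gives $|A|\geq n\cdot|H|\geq|\Gamma|$, a contradiction.
\end{proof}

\end{document}
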